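# Manifolds need not bound efficiently: a quadratic lower bound for PL null-cobordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 20$ divisible by 4, we construct oriented null-cobordant manifolds with at most $N$ simplices all of whose oriented fillings need at least $cN^2$ simplices. This answers the piecewise linear version of Gromov's linear bordism problem in the negative. We also show that the largest Pontryagin number of a manifold with $N$ simplices is $e^{\Theta(N)}$ in every dimension $4k\ge 8$.

## 1. Introduction

Kalmár [Ka, Corollary 2.7] shows by an explicit construction that a manifold with an oriented simple fold map of codimension $-1$ is null-cobordant. He deduces Rokhlin's theorem that oriented 3-manifolds bound [Ka, Remark 2.8], and compares his argument with that of Costantino and Thurston [CT]. They use the singular fibers of a map to the plane to build a filling and to control its size. The general question behind such constructions is:

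> If a manifold bounds, does it bound a manifold of comparable size?

For a compact PL manifold $M$, let $\Delta(M)$ be the least number of top-dimensional simplices in a PL triangulation. A *filling* of a closed oriented $M$ is a compact oriented PL manifold $W$ with $\partial W\cong M$.

Gromov [G2, G3] conjectured a linear bound for smooth null-cobordisms, with size measured by volume under bounded geometry. The PL version of his problem asks whether every null-cobordant $n$-manifold has a filling with
$$\Delta(W)\le C(n)\,\Delta(M).$$
It is recorded as open, in this form, in [Li].

### Previous results

- Costantino and Thurston [CT] proved $\Delta(W)=O(\Delta(M)^2)$ for $n=3$.
- Chambers, Dotterrer, Manin and Weinberger [CDMW] proved the bound $O(V^{1+\varepsilon})$ for smooth manifolds of bounded geometry and volume $V$.
- Manin and Weinberger [MW] proved the bound $O(N^{1+\varepsilon})$ for triangulations with $N$ simplices and bounded vertex degrees, and for all triangulations when $n=3$. For arbitrary triangulations they note that there is a computable bound. They add that "there is no indication that the true answer is any more nonlinear than it is for smooth bordism."
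- Linear bounds hold for a related problem, bordism to a trivial end over an enlarged group. See [Li] and the work of Cha–Lim and Lim–Weinberger described there.

To my knowledge, no superlinear lower bound for general fillings was known. There is a quadratic lower bound in [MW] for filling certain spheres by *discs of bounded geometry*, but those spheres have linear fillings, namely cones.

### New results

**Theorem A.** *Let $n\ge 20$ be divisible by 4. There are constants $c,C>0$ and closed connected oriented smooth $n$-manifolds $M_K$, $K\ge1$, such that:*

1. *$M_K$ bounds a compact oriented smooth manifold;*
2. *$\Delta(M_K)\le CK$;*
3. *every filling $W$ of $M_K$ has $\Delta(W)\ge cK^2$.*

No condition is placed on the topology of $W$, on its local geometry, or on the triangulation it induces on $M_K$. So the linear bound fails, and so does every bound $o(\Delta(M)^2)$. In particular, the hypothesis of bounded geometry cannot be removed from the theorem of Manin and Weinberger.

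**Theorem B.** *Let $d\ge8$ be divisible by 4. For large $N$, the largest absolute value of a Pontryagin number of a closed oriented PL $d$-manifold $Z$ with $\Delta(Z)\le N$ lies between $e^{cN}$ and $e^{CN}$. Here $c,C>0$ depend only on $d$.*

Examples with quadratic growth appear in [MW], obtained by coning off the spherical boundary of a plumbing. We use that idea in Section 5.

### Idea of the proof

We construct $d$-manifolds $X^d_K$ with $O(K+1)$ simplices that are rationally cobordant to $2^K$ copies of $X^d_0$. Then
$$X^8_K\times X^d_0\qquad\text{and}\qquad X^8_0\times X^d_K$$
are both small, and they are rationally cobordant. The point is that moving the scalar $2^K$ from one factor to the other is expensive.

In any cobordism, the class $p_1^2$ is dual to a cycle in which a coefficient of size $e^{t}$ can occur only on a simplex lying in at least $ct$ top simplices. A divisibility property of a second characteristic class forces the large coefficients to be spread over about $K$ simplices. Each of these costs about $K$.

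### Conventions

Triangulations are simplicial complexes compatible with the PL structure. Allowing $\Delta$-complexes, as in [CT], changes only the constants. We write $|Z|$ for the number of top simplices of a triangulated manifold $Z$, and $\deg\sigma$ for the number of top simplices containing $\sigma$.

Pontryagin classes are rational, so they are defined for PL manifolds. We write $L_i$ for the Hirzebruch classes and $s_i$ for the Newton polynomials in the Pontryagin classes. Both have degree $4i$, and each family generates $\mathbb Q[p_1,p_2,\dots]$. We have
$$s_1=p_1,\qquad s_i(A\times B)=s_i(A)\times1+1\times s_i(B).$$

The letters $c,C$ denote positive constants, which may change from line to line. They depend only on the dimension and on the characteristic class under discussion.

## 2. A lemma from linear algebra

**Lemma 2.1.** *Let $A$ be an integer matrix with $m$ columns, each of Euclidean length at most $R$, where $R\ge1$.*

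*(a) The real kernel of $A$ is spanned by integer vectors $x$ with $\|x\|_\infty\le R^m$.*

*(b) If a real row vector $\ell$ vanishes on $\ker A$, then $\ell=yA$ for some $y$ with $\|y\|_\infty\le mR^m\|\ell\|_\infty$.*

*Proof.* We may assume $A\neq0$. By Hadamard's inequality, every minor of $A$ has absolute value at most $R^m$. Choose an invertible square submatrix $B$ of size $\operatorname{rank}A$. The rows of $A$ that meet $B$ span the row space.

For each column outside $B$, Cramer's rule gives a kernel vector supported on that column and the columns of $B$. Its entry at that column is $\det B$, and its other nonzero entries are minors up to sign. These vectors form a basis of the kernel, which proves (a).

In (b), $\ell$ lies in the row space, so $\ell=yA$ with $y$ supported on the rows of $B$. On those rows $y=\ell_BB^{-1}$, where $\ell_B$ is the restriction of $\ell$ to the columns of $B$. Since $|\det B|\ge1$, the entries of $B^{-1}$ have absolute value at most $R^m$. ∎

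## 3. Characteristic cycles with locally bounded coefficients

**Proposition 3.1.** *Let $q$ be a homogeneous polynomial of positive degree in the Pontryagin classes. Let $Z$ be a closed oriented triangulated manifold. Then $q(Z)$ is Poincaré dual to a real simplicial cycle $\sum_\sigma z_\sigma\sigma$ with*
$$|z_\sigma|\le e^{C\deg\sigma}.$$

We use a theorem of Gaifullin, which refines work of Levitt and Rourke [LR]. A finite list $Y_1,\dots,Y_a$ of oriented combinatorial spheres is *balanced* if the vertices of $Y_1\sqcup\dots\sqcup Y_a$ can be paired off so that the links in each pair are isomorphic by an orientation-reversing isomorphism.

**Theorem 3.2** (Gaifullin [Ga1]; [Ga2, Theorem 1.2, equation $(*)$ in §1, and §5]). *For each $l\geq 1$ there is a rational-valued function $f$ on isomorphism classes of oriented combinatorial $(4l-1)$-spheres, satisfying $f(-Y)=-f(Y)$, with the following properties.*

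*(i) For every closed oriented triangulated manifold $Z$, the chain $\sum_{\operatorname{codim}\sigma=4l}f(\operatorname{lk}\sigma)\,\sigma$ is a cycle Poincaré dual to $L_l(Z)$.*

*(ii) For every balanced list $Y_1,\dots,Y_a$ of such spheres, there are an integer $t\ge1$ and a closed oriented $4l$-manifold $T$ with a cubical cell decomposition, whose vertex links are exactly $t$ copies of the barycentric subdivision of each $Y_i$, such that*
$$f(Y_1)+\dots+f(Y_a)=\operatorname{sign}(T)/t .$$

*Proof of Proposition 3.1.* Let $Z'$ be the barycentric subdivision, and let $D\sigma\subset Z'$ be the cell dual to $\sigma$. It is a ball whose boundary is the barycentric subdivision of $\operatorname{lk}\sigma$. We use three standard facts.

- The faces of $D\sigma$ are the cells $D\tau$ with $\tau\supset\sigma$. For these, $\deg\tau\le\deg\sigma$.
- The cell $D\sigma$ contains at most $C\deg\sigma$ simplices of $Z'$.
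- Sending a cellular cochain $u$ on the dual complex to the chain $\sum u(D\sigma)\sigma$ realizes Poincaré duality.

**Step 1. The class $L_l(Z)$ is represented by a cellular cocycle $u$ with $|u(D\sigma)|\le C\deg\sigma$.**

Let $\gamma=\sum\gamma_\sigma D\sigma$ be an integral cellular $4l$-cycle. Orient the cells so that $\gamma_\sigma\ge0$, and orient $\operatorname{lk}\sigma$ as $\partial D\sigma$.

The facets of $D\sigma$ are the cells $D(\sigma*v)$, for $v$ a vertex of $\operatorname{lk}\sigma$. The link of $v$ in $\operatorname{lk}\sigma$ is $\operatorname{lk}(\sigma*v)$. Since $\partial\gamma=0$, every $(4l-1)$-cell occurs as a facet equally often with each orientation. Hence the list consisting of $\gamma_\sigma$ copies of each $\operatorname{lk}\sigma$ is balanced.

By Theorem 3.2,
$$|\langle L_l(Z),\gamma\rangle|=\Big|\sum\gamma_\sigma f(\operatorname{lk}\sigma)\Big|=|\operatorname{sign}T|/t .$$
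The sphere $\operatorname{lk}\sigma$ has $\deg\sigma$ top simplices. Counting corners of cubes shows that $T$ has at most $Ct\sum\gamma_\sigma\deg\sigma$ cells. The absolute value of the signature is at most the number of cells. Therefore
$$|\langle L_l(Z),\gamma\rangle|\le C\sum_\sigma|\gamma_\sigma|\deg\sigma .$$

By homogeneity and continuity, this holds for all real cycles. By the Hahn–Banach theorem, the functional $\gamma\mapsto\langle L_l(Z),\gamma\rangle$ extends to all real chains with the same bound. The extension $u$ vanishes on boundaries, so it is a cocycle, and it represents $L_l(Z)$.

**Step 2. The class $L_l(Z)$ is represented by a simplicial cocycle $v$ on $Z'$ with $\|v|_{D\sigma}\|_\infty\le e^{C\deg\sigma}$ for all $\sigma$.**

Put $j=4l$. On each $j$-dimensional cell $D\sigma$, give one coherently oriented $j$-simplex the value $u(D\sigma)$, and give the others the value $0$.

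Now suppose $D\sigma$ has dimension $i>j$, and $v$ is already defined as a cocycle on $\partial D\sigma\cong S^{i-1}$. Then $v$ vanishes on every $j$-cycle of this sphere. For $i=j+1$ this follows from $\delta u=0$. For $i>j+1$ it follows from $H_j(S^{i-1})=0$.

Apply Lemma 2.1(b) to the boundary matrix of this sphere in degree $j$. It has at most $C\deg\sigma$ columns, each of length $\sqrt{j+1}$. We obtain $v=\delta w$ on $\partial D\sigma$, with
$$\|w\|_\infty\le e^{C\deg\sigma}\,\|v|_{\partial D\sigma}\|_\infty .$$
Extend $w$ by zero over $D\sigma$, and define $v=\delta w$ there. This leaves $v$ unchanged on $\partial D\sigma$.

The induction has at most $\dim Z$ stages, and $\deg\tau\le\deg\sigma$ for every face $D\tau$ of $D\sigma$. This gives the stated bound. The subdivision chain map pulls $v$ back to $u$, so $v$ represents $L_l(Z)$.

**Step 3. Products.**

Write $q$ as a polynomial in the $L_l$. Substitute the cocycles from Step 2, using the simplicial cup product on $Z'$. The resulting cocycle represents $q(Z)$, and its values on simplices of $D\sigma$ have absolute value at most $e^{C\deg\sigma}$.

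Evaluate it on each dual cell $D\sigma$ of the appropriate dimension. Each evaluation is a sum of at most $C\deg\sigma$ such values. These sums are the required coefficients $z_\sigma$. ∎

## 4. An obstruction to small fillings

**Theorem 4.1.** *Let $M$ be a closed oriented PL manifold of dimension $d+8$, where $d\geq 1$. Let $\omega\in H^d(M;\mathbb R)$ and $K\ge1$. Suppose that:*

1. *$\omega$ is represented by a singular cocycle with values in $[-1,1]$;*
2. *$|\langle p_1(M)^2\smile\omega,[M]\rangle|\ge2^K$;*
3. *there is a homogeneous polynomial $s$ of degree $d$ in the Pontryagin classes such that, for all $h\in H_d(M;\mathbb Z)$,*
$$\langle s(M),h\rangle=0\quad\Longrightarrow\quad\langle\omega,h\rangle\in2^K\mathbb Z .$$

*Then every filling $W$ of $M$ has $\Delta(W)\ge cK^2$, where $c>0$ depends only on $d$.*

*Proof.* Take a minimal triangulation of $W$ and subdivide it barycentrically once. Put $N=|W|$, so that $N\le C\Delta(W)$. We will show that $2^K\le e^{C\sqrt N}$.

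**Setup.** Let $S$ be the set of $(d+1)$-simplices of $W$ not contained in $M$. Then
$$\#S\le\sum_{\sigma\in S}\deg\sigma\le CN. \tag{4.1}$$
Let $A$ be the matrix of $\partial\colon C_{d+1}(W,M)\to C_d(W,M)$. Its columns are indexed by $S$. Each column has at most $d+2$ nonzero entries, all equal to $\pm1$. Put $R=\sqrt{d+2}$.

Order the vertices. By (1), $\omega$ is represented on the induced triangulation of $M$ by a simplicial cocycle with values in $[-1,1]$. Extend this by zero to a cochain $\tilde\omega$ on $W$. Define a row vector $\ell$ by $\ell_\sigma=\tilde\omega(\partial\sigma)$ for $\sigma\in S$. Then $\|\ell\|_\infty\le d+2$. If $Ax=0$, then $\partial x$ is a cycle in $M$, and
$$\ell x=\langle\omega,[\partial x]\rangle. \tag{4.2}$$

After the subdivision, $M$ is a full subcomplex of $W$, so the double of $W$ is a closed triangulated manifold. Apply Proposition 3.1 to $p_1^2$ on the double, and keep only the simplices in $S$. These have the same degree in $W$ as in the double.

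By naturality of the cap product, the result is a relative cycle $z$ representing $p_1(W)^2\frown[W,M]$. Its boundary represents $\pm p_1(M)^2\frown[M]$. Using (2) and (4.2), we get
$$Az=0,\qquad|\ell z|\ge2^K,\qquad|z_\sigma|\le e^{C\deg\sigma}. \tag{4.3}$$

Call $\sigma\in S$ *heavy* if $\deg\sigma>\sqrt N$. By (4.1), the number $m$ of heavy simplices is at most $C\sqrt N$. Let $A_H$ and $\ell_H$ be the restrictions of $A$ and $\ell$ to the heavy columns.

**Case 1: $\ell_H$ does not vanish on $\ker A_H$.**

By Lemma 2.1(a), there is an integral relative cycle $x$, supported on heavy simplices, with $\ell x\ne0$ and $\|x\|_\infty\le R^m$.

The class $[\partial x]\in H_d(M;\mathbb Z)$ maps to zero in $W$. Since $s(M)$ is the restriction of $s(W)$, we have $\langle s(M),[\partial x]\rangle=0$. By (3) and (4.2), $\ell x$ is a nonzero multiple of $2^K$. Hence
$$2^K\le|\ell x|\le(d+2)\,mR^m\le e^{C\sqrt N}.$$

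**Case 2: $\ell_H$ vanishes on $\ker A_H$.**

By Lemma 2.1(b), $\ell_H=yA_H$ with $\|y\|_\infty\le(d+2)mR^m$. (If $m=0$, take $y=0$.) The vector $\ell'=\ell-yA$ vanishes on all heavy simplices, and
$$\|\ell'\|_\infty\le(d+2)(1+\|y\|_\infty)\le e^{C\sqrt N}.$$
Since $Az=0$, we have $\ell z=\ell'z$. Only simplices of degree at most $\sqrt N$ contribute to $\ell'z$. By (4.1) and (4.3),
$$2^K\le|\ell'z|\le CN\cdot e^{C\sqrt N}\cdot e^{C\sqrt N}.$$

In both cases $K\le C\sqrt N$, so $\Delta(W)\ge cK^2$. ∎

## 5. Small manifolds with exponentially large Pontryagin numbers

**Proposition 5.1.** *Let $d=4k\ge8$. There are closed oriented smooth 3-connected $d$-manifolds $X^d_K$, $K\ge0$, such that:*

*(a) $\Delta(X^d_K)\le C(K+1)$;*

*(b) every Pontryagin number of $X^d_K$ is $2^K$ times the corresponding number of $X^d_0$;*

*(c) $s_k[X^d_0]\ne0$, and $p_1^2[X^8_0]\ne0$.*

*Proof.* Put $r=d-4$.

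**Step 1. Two twisted pieces.**

Let $p\in\{4,r\}$ and $b=d-p\geq 4$. Choose a stable vector bundle over $S^p$ with $p_{p/4}\ne0$. After passing to a multiple, it is stably fiber homotopy trivial, because the relevant stable homotopy group of spheres is finite. So its stable PL class comes from $\pi_p(G/PL)$.

For $b\ge3$, the stabilization map $G_b/\widetilde{PL}_b\to G/PL$ is a homotopy equivalence [RS]. Hence there is a fiber homotopy trivial $b$-dimensional block bundle over $S^p$ that is stably isomorphic to our vector bundle.

Its total space is a compact oriented PL $d$-manifold. It is a product $D^p\times D^b$ over each hemisphere. On the core sphere, its stable tangent bundle is a vector bundle with $s_{p/4}\neq0$. When $d=8$, the core has self-intersection zero, by fiber homotopy triviality.

Fix such total spaces $U$ over $S^4$ and $V$ over $S^r$.

**Step 2. The repeating piece.**

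Plumb $S^4\times D^r$ and $D^4\times S^r$ at two points, both with sign $-1$. The result is oriented and homotopy equivalent to $S^4\vee S^r\vee S^1$. It has a handle decomposition with indices at most $d-4$, so its boundary has the same fundamental group $\mathbb Z$.

Attach a 2-handle along a boundary circle generating this group, and call the result $Q$. Then $Q\simeq S^4\vee S^r$.

Mark two more disjoint plumbing boxes $D^4\times D^r$ in $Q$, one in each of the two original pieces. By general position the attaching circle misses a boundary fiber of each piece, so these boxes can be chosen disjoint from the 2-handle. Also mark one plumbing box in $U$ and one in $V$. Choose all markings compatibly with the orientations of the manifolds and their cores.

**Step 3. The chain.**

Take copies $Q_1,\dots,Q_K$ of $Q$, with core spheres $u_i\cong S^4$ and $v_i\cong S^r$. Let $u_0$ be the core of $U$, and let $v_{K+1}$ be the core of $V$. For $0\le i\le K$, plumb $u_i$ to $v_{i+1}$ by identifying the marked boxes. Call the result $Y_K$.

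The intersection numbers are
$$u_i\cdot v_{i+1}=1\quad(0\le i\le K),\qquad u_i\cdot v_i=-2\quad(1\le i\le K), \tag{5.1}$$
and all other pairs of cores have intersection number zero. The matrix $(u_i\cdot v_{j+1})_{0\le i,j\le K}$ is triangular with diagonal entries $1$.

The manifold $Y_K$ is homotopy equivalent to the wedge of its core spheres. Its handles have indices $0,1,2,4,r$, with the plumbing boxes as 0-handles. These indices are at most $d-4$, so $\partial Y_K$ is connected and simply connected.

The intersection pairing is unimodular, so $H_i(Y_K)\to H_i(Y_K,\partial Y_K)$ is an isomorphism for $0<i<d$. Hence $\partial Y_K$ is a homotopy sphere of dimension at least 7. By the generalized Poincaré conjecture [Sm], it is a PL sphere. Therefore
$$\widehat Y_K=Y_K\cup\operatorname{cone}(\partial Y_K)$$
is a closed oriented 3-connected PL manifold.

**Step 4. Counting simplices.**

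The three models $U,Q,V$ do not depend on $K$. Triangulate them so that the marked boxes are subcomplexes. The finitely many induced triangulations of $D^4\times D^r$ have a common subdivision. Extend it to subdivisions of the three models. Then subdivide barycentrically, so that the boxes are full subcomplexes.

These triangulations glue to a triangulation of $Y_K$ with at most $C(K+1)$ top simplices. Coning the boundary adds at most $(d+1)|Y_K|$ more. So $\Delta(\widehat Y_K)\le C(K+1)$.

**Step 5. Pontryagin numbers.**

Let $u_i^*,v_i^*$ be the cohomology basis dual to the cores. Put
$$\alpha=\langle s_1,u_0\rangle,\qquad\beta=\langle s_{k-1},v_{K+1}\rangle .$$
These numbers are nonzero and independent of $K$. The tangent bundle is stably trivial on all other cores.

By (5.1), the class
$$w=v_1+2v_2+\dots+2^Kv_{K+1}$$
satisfies $u_0\cdot w=1$ and $u_i\cdot w=0$ for $i\ge1$. So $w$ is Poincaré dual to $u_0^*$, and
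$$\langle u_0^*\smile v_{K+1}^*,[\widehat Y_K]\rangle=2^K .$$

Suppose $d>8$. Then $s_1=\alpha u_0^*$ and $s_{k-1}=\beta v_{K+1}^*$, so
$$s_1s_{k-1}[\widehat Y_K]=2^K\alpha\beta .$$
For $1<i<k-1$ we have $s_i=0$, because $H^{4i}=0$. Also $s_1^2=0$, because $H_8$ is zero or generated by spheres. Hence all other decomposable monomials in the $s_i$ of degree $d$ vanish. The middle homology is zero, so the signature is zero.

Suppose $d=8$. Then $s_1=\alpha u_0^*+\beta v_{K+1}^*$. The $u_i$ and the $v_i$ span complementary isotropic subspaces. So the signature is zero, and $(u_0^*)^2=(v_{K+1}^*)^2=0$. Hence
$$s_1^2[\widehat Y_K]=2^{K+1}\alpha\beta .$$

It remains to compute $s_k$. The total Hirzebruch class is $\exp(\sum_i\lambda_is_i)$, where
$$\log\frac{x}{\tanh x}=\sum_{i\ge1}\lambda_ix^{2i},\qquad \lambda_i=\frac{2^{2i}(2^{2i}-2)B_{2i}}{2i\,(2i)!}\ne0 ,$$
and the $B_{2i}$ are Bernoulli numbers. The signature theorem gives
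$$0=\lambda_k\,s_k[\widehat Y_K]+\epsilon\,\lambda_1\lambda_{k-1}\,s_1s_{k-1}[\widehat Y_K],$$
with $\epsilon=1/2$ for $k=2$ and $\epsilon=1$ otherwise. Thus $s_k[\widehat Y_K]=2^Ks_k[\widehat Y_0]\ne0$. So the PL manifolds $\widehat Y_K$ satisfy (a), (b) and (c).

**Step 6. Smoothing.**

The stable tangent bundle of $Y_K$ is a vector bundle on each core, and $Y_K$ is homotopy equivalent to the wedge of the cores. By smoothing theory [HM], $Y_K$ has a compatible smooth structure.

Let $\theta$ be the order of the finite group of smooth homotopy $(d-1)$-spheres [KM]. The boundary connected sum of $\theta$ copies of $Y_K$ has the standard sphere as its boundary. Cap it with a disc to obtain $X^d_K$.

This manifold is PL homeomorphic to the connected sum of $\theta$ copies of $\widehat Y_K$. Since $\theta$ depends only on $d$, properties (a), (b) and (c) are preserved. ∎

## 6. Proofs of the main theorems

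### Proof of Theorem A

Write $n=d+8$ with $d=4k\ge12$. Let $\Sigma$ be a closed hyperbolic surface of genus 2, and let $\Sigma^{2k}$ be the product of $2k$ copies of it. Define
$$F=X^d_0\,\#\,\Sigma^{2k},\qquad P=X^8_K\times F,\qquad P'=X^8_0\times X^d_K,$$
$$M_K=P\,\#\,P\,\#\,(-P')\,\#\,(-P').$$

**The manifold $M_K$ bounds.** The manifold $\Sigma^{2k}$ is null-cobordant. By Proposition 5.1(b), both $P$ and $P'$ represent $2^K[X^8_0][X^d_0]$ in $\Omega^{SO}_n\otimes\mathbb Q$. So all Pontryagin numbers of $M_K$ vanish. Its Stiefel–Whitney numbers vanish because each summand occurs twice. By Wall's theorem [Wa], $M_K$ is a smooth oriented boundary.

**The manifold $M_K$ is small.** The product of a triangulated 8-manifold $Z_1$ and a triangulated $d$-manifold $Z_2$ has a triangulation with $\binom n8|Z_1||Z_2|$ top simplices. In each of $P$ and $P'$, one factor is independent of $K$ and the other has $O(K)$ simplices. Since $\Delta$ is subadditive under connected sum, $\Delta(M_K)\le CK$.

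**Every filling is large.** In degrees strictly between $0$ and $n$, the cohomology and Pontryagin classes of $M_K$ split over the four summands. Define two integral classes of degree $d$:

- $\omega$ is the pullback of the orientation class of $F$ on each copy of $P$, and zero on the copies of $P'$;
- $\omega'$ is the pullback of the orientation class of $X^d_K$ on each copy of $P'$, and zero on the copies of $P$.

We check the three hypotheses of Theorem 4.1 for $\omega$.

(1) We use the standard bounded cocycle [G1]. Assign to a singular triangle in $\Sigma$ the signed area of its geodesic straightening, divided by $4\pi$. This cocycle represents the orientation class of $\Sigma$ and has values in $[-\frac14,\frac14]$. Taking cup products, the orientation class of $\Sigma^{2k}$ has a representative bounded by $4^{-2k}$.

The class $\omega$ is the sum of the pullbacks of this class under the two maps
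$$M_K\to P\to F\to\Sigma^{2k},$$
given by collapse, projection and collapse. So $\omega$ has a representative with values in $[-1,1]$.

(2) We have
$$\langle p_1(M_K)^2\smile\omega,[M_K]\rangle=2\,p_1^2[X^8_K]=2^{K+1}\,p_1^2[X^8_0].$$
The last factor is a nonzero integer, by Proposition 5.1(c) and because $X^8_0$ is smooth.

(3) The class $s_k$ is additive on products. It vanishes on 8-manifolds, because $4k>8$. Put $\mu=s_k[X^d_0]\ne0$. Then $s_k[F]=\mu$ and $s_k[X^d_K]=2^K\mu$. Hence
$$s_k(M_K)=\mu\,(\omega+2^K\omega').$$
If $h$ is an integral class with $\langle s_k(M_K),h\rangle=0$, then
$$\langle\omega,h\rangle=-2^K\langle\omega',h\rangle\in2^K\mathbb Z .$$

Theorem 4.1 now gives $\Delta(W)\ge cK^2$ for every filling $W$. ∎

### Proof of Theorem B

Apply Proposition 3.1 to a monomial $q$ of top degree. Then $q[Z]$ is a sum of at most $(d+1)N$ terms, each of absolute value at most $e^{CN}$. This gives the upper bound.

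For the lower bound, $|s_k[X^d_K]|\ge2^K$, and $s_k$ is a fixed linear combination of Pontryagin monomials. Take $K$ proportional to $N$ in Proposition 5.1. ∎

## 7. Remarks

**Prescribed boundary triangulations.** The summand $\Sigma^{2k}$ serves only to make the argument independent of the triangulation of $\partial W$. Suppose instead that the filling must extend a given triangulation. Then we may take $F=X^d_0$, which makes $M_K$ 3-connected.

Indeed, hypothesis (1) was used only to obtain a simplicial representative of $\omega$ with values in $[-1,1]$. In the product triangulation, such a representative is the pullback of the cochain dual to one top simplex of $F$. We form the connected sums away from its support. The bound survives barycentric subdivision, by pulling back along a simplicial approximation of the identity.

**What is not decided.** Theorem A does not settle Gromov's conjecture under bounded geometry. By Proposition 3.1 and hypotheses (1) and (2), a triangulation of $M_K$ with vertex degrees at most $L$ has at least $c\,e^{-CL}2^K$ simplices. The small triangulations of $M_K$ therefore have unbounded degrees, which is consistent with [MW].

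The argument also leaves open the unoriented problem, the dimensions not covered by Theorem A, and whether arbitrary triangulations admit a polynomial upper bound.
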